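# Exact Simulation of Diffusions by Geodesic Walks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an algorithm that samples the solution of an elliptic stochastic differential equation in $\mathbb R^n$ at a given time, with no discretization error and with expected cost polynomial in $n$. The earlier general method, due to Blanchet and Zhang, has infinite expected running time. Our algorithm is a geodesic walk in the metric given by the inverse of the diffusion matrix, with a random step size and a rejection filter. Under bounds on two derivatives of the diffusion matrix and one derivative of the drift, it makes $O(n^2)$ evaluations of the coefficients per unit of time. On a complete Riemannian manifold, given exact geodesics, the number of steps per unit of time depends only on the dimension, the curvature and the derivative of the drift. A variant uses no derivatives and handles Hölder diffusion matrices with bounded measurable drift.

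## 1 Introduction

Simulating the stochastic differential equation (SDE)
$$dX_t=b(X_t)\,dt+\sigma(X_t)\,dW_t,\qquad a=\sigma\sigma^T\succ0, \tag{1}$$
is a basic task in Monte Carlo computation. Time-stepping schemes are biased, and the cost of reducing the bias to $\varepsilon$ grows as a power of $1/\varepsilon$. An *exact* sampler stops after finitely many operations and returns a point with precisely the law of $X_T$.

Beskos and Roberts [BR05] found such a sampler in one dimension. It was extended in [BPR06, CH13] and applied to inference in [BPRF06]. These methods change variables so that $a$ becomes the identity, and then accept or reject Brownian paths. For $n\ge2$ the change of variables exists only if the metric $a^{-1}$ is flat. Brownian paths cannot be proposed without it, since they have the wrong quadratic variation.

Outside the flat case, exact samplers exist for special processes such as spherical Brownian motion [MMU20]. Expectations can be estimated without bias [RG15, BK15, HTT17], but these estimators use signed weights and do not produce samples. Blanchet and Zhang [BZ20] gave the first exact sampler for general smooth uniformly elliptic equations, using rough paths and Bernoulli factories. It halts almost surely, but its expected running time is infinite. To our knowledge, whether finite expected time is possible has remained open.

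We show that it is possible, with a cost polynomial in the dimension. The construction combines two ideas.

**Geodesic steps.** Lee and Vempala [LV16] sample polytopes by simulating an SDE along geodesics of the metric $a^{-1}$. In normal coordinates the diffusion matrix is constant to first order, so the leading error of a Gaussian step disappears. They control the density of the step through Jacobi fields and add a Metropolis filter. That filter corrects the stationary distribution but not the law at a finite time. We keep their step and their use of Jacobi fields, and we replace the filter.

**Subsolutions.** We shrink the density of the step until it is a subsolution of the Fokker–Planck equation. The mass that it loses then defines a probability distribution on pairs (time, position). Restarting the diffusion from a pair with this distribution does not change its law at time $T$. Our filter samples such a pair.

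The second idea has several precursors. Correcting a Gaussian by its defect is Levi's parametrix method, whose signed probabilistic form appears in [BK15]. Radial subsolutions give the heat kernel comparison of Cheeger and Yau [CY81]. Restarting from an explicit mean value formula is Muller's walk on spheres [Mu56], which has space-time versions [DH13]. Ermakov, Nekrutkin and Sipin [ENS89] extended that walk to variable coefficients, using Levi functions whose defect has one sign. These walks approach a boundary and are stopped near it, which leaves a bias. We add a truncation whose defect dominates the error of a geodesic step in high dimension, and a last step that lands on time $T$.

### 1.1 Algorithm

As usual in exact simulation, we allow real arithmetic, elementary functions, and uniform and Gaussian random numbers.

At the current point $x$ the walk has a step size $h$, a *chart* $\Psi_t(v)$ and a *weight* $\theta(t,v)$. The chart drifts for time $t$ and follows a geodesic with velocity $v\in\mathbb R^n$. For equation (1), the second-order expansion of the geodesic is enough:
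$$\Psi_t(v)=x+t\beta+\sigma v-\tfrac12\Gamma(\sigma v,\sigma v),\qquad \beta=b+\tfrac12\sum_{i,j}a_{ij}\Gamma(e_i,e_j),\qquad\theta=1. \tag{2}$$
Here $\Gamma$ is the Christoffel symbol of $a^{-1}$, and all coefficients are evaluated at $x$.

Let $G_t$ be the density of $N(0,tI)$. For a parameter $\gamma\in(0,1]$, put
$$N=\frac{n+2}{\gamma},\qquad w=\frac{|v|^2}{Nt},\qquad \zeta=1-\Big(\frac th\Big)^{\gamma}(1+w^2),\qquad k(t,v)=G_t(v)\,\zeta_+^3. \tag{3}$$
The geodesic walk uses $\gamma=1$; other values are needed only in Section 6. Let $\pi_t$ be the probability density proportional to $(1+w^2)G_t$. It is easy to sample: the direction is uniform, and $|v|^2/t$ is a mixture of $\chi^2_n$ and $\chi^2_{n+4}$ with weights proportional to $1$ and $n(n+2)/N^2$.

Let $\tilde L$ be the generator written in the coordinate $v$, and $\tilde L^*$ its adjoint for Lebesgue measure. The *defect* is
$$f=(\tilde L^*-\partial_t)(\theta k). \tag{4}$$
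It is given explicitly in (10) and (12) below. Both $\theta k$ and $f$ are taken to be zero where $\zeta\le0$.

> **Exact Geodesic Walk.** Start with $x=X_0$ and remaining time $\tau=T$. While $\tau>0$, flip a fair coin.
>
> - **Heads:** set $t=\tau$ and draw $v\sim G_t$. Accept with probability $\theta k/(144\,G_t)$.
> - **Tails:** draw $t$ uniformly from $(0,h)$ and $v\sim\pi_t$. If $t<\tau$, accept with probability $hf/(144\,\pi_t)$.
>
> On acceptance, replace $(x,\tau)$ by $(\Psi_t(v),\tau-t)$. When $\tau=0$, output $x$.

A rejection does not advance the clock. We have not optimized the constants.

### 1.2 Main results

Let the SDE be defined on an open set $M\subseteq\mathbb R^n$, and take $\sigma$ to be square. We measure smoothness in the local metric. For $x\in M$, set
$$a_x(z)=\sigma(x)^{-1}a(x+\sigma(x)z)\,\sigma(x)^{-T},\qquad b_x(z)=\sigma(x)^{-1}b(x+\sigma(x)z).$$
A continuous function $K:M\to(0,\infty)$ is a *smoothness bound* if the following holds for all $x\in M$ and $|z|\le K(x)^{-1/2}$. The point $y=x+\sigma(x)z$ lies in $M$, we have $K(y)\ge K(x)/4$, and
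$$\|Da_x(z)\|^2,\ \|D^2a_x(z)\|\le K(x),\qquad |b_x(z)|\le n\sqrt{K(x)},\qquad\|Db_x(z)\|\le nK(x).$$
All norms are operator norms. The algorithm is given $K$.

**Theorem 1 (Exact simulation).** *Let $a\in C^2$ and $b\in C^1$ have a smoothness bound $K$ with $\bar K=\mathbb E\int_0^TK(X_t)\,dt<\infty$. The walk with chart (2) and $h=\Theta(1/(n^2K(x)))$ returns a point with exactly the law of $X_T$. In expectation it makes $O(1+n^2\bar K)$ evaluations of $(a,Da,D^2a,b,Db,K)$, each followed by $\mathrm{poly}(n)$ arithmetic operations.*

For example, suppose that $\Lambda^{-1}I\preceq a\preceq\Lambda I$, that $\|Da\|,\|D^2a\|\le\Lambda$, and that $|b|,\|Db\|\le n\Lambda$. Then $K=\Lambda^5$ works, and the cost is $O(1+n^2\Lambda^5T)$.

Unbounded coefficients are allowed too. If $b$ and $\sigma$ grow at most linearly and $a^{-1},Da,D^2a,Db$ grow at most polynomially, we can take $K=C(1+|x|)^p$. Then $\bar K<\infty$ because $X$ has bounded moments on $[0,T]$.

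The diffusion matrix may also degenerate at the boundary of $M$.

**Corollary 2 (Barrier diffusions).** *Let $\phi$ be the logarithmic barrier of a bounded polytope or spectrahedron in $\mathbb R^n$. The diffusion with $a=(\nabla^2\phi)^{-1}$ and $b=-\frac12a\nabla\log\det\nabla^2\phi$ can be sampled exactly at time $T$ with $O(1+n^2T)$ expected evaluations, from any interior point and for any number of constraints.*

For polytopes, this is the SDE that [LV16] discretizes. It is also the diffusion step of the mirror-Langevin algorithm of Ahn and Chewi [AC21], whose analysis assumes that this step is performed exactly.

With true geodesics the bound becomes independent of coordinates. A *geodesic query* follows the drift for a given time and then solves the geodesic and Jacobi equations in a given direction. It also evaluates the drift and its divergence at the endpoints.

**Theorem 3 (Manifolds).** *Let $M$ be a complete $n$-dimensional Riemannian manifold and $B$ a smooth vector field. Suppose that for some $K>0$ and all unit tangent vectors $u$,*
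$$\|R(\cdot,u)u\|_F\le K,\qquad|\mathrm{Ric}(u,u)|\le K,\qquad|\nabla_uB|\le K.$$
*Then the diffusion with generator $\frac12\Delta_M+B$ can be sampled exactly at time $T$ with $O(1+nKT)$ expected geodesic queries.*

No bound on the injectivity radius or on $|B|$ is needed. Our last result removes differentiability, at a higher cost in $n$.

**Theorem 4 (Rough coefficients).** *Let $M=\mathbb R^n$ and $\alpha\in(0,1]$. Suppose that $\Lambda^{-1}I\preceq a\preceq\Lambda I$, that $\|a(x)-a(y)\|\le\Lambda|x-y|^\alpha$, and that $b$ is Borel with $|b|\le\Lambda\sqrt n$. Then $X_T$ can be sampled exactly with $O_{\Lambda,\alpha}(1+n^{1+2/\alpha}T)$ expected evaluations of $a$ and $b$ alone, each followed by $\mathrm{poly}(n)$ operations.*

By the Markov property, each theorem also gives the exact joint law at any finite set of times.

### 1.3 Discussion and open problems

The three bounds show what the geometry contributes. A straight Gaussian step leads to $n^3$ steps per unit of time (Theorem 4 with $\alpha=1$). Bending the step by the Christoffel symbol gives $n^2$. Along a true geodesic, the Gauss lemma removes the second-order error term altogether, and only curvature and drift remain.

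We do not know the optimal dependence on $n$, and we do not analyze bit complexity. Some nondegeneracy is needed, since $a=0$ would ask for the exact solution of an ODE. Hypoelliptic equations and exit times from a domain are natural next cases, and our results do not cover them.

### 1.4 Outline

Section 2 collects standard facts. Section 3 proves that the walk is exact for any chart whose defect is close to the defect for Brownian motion, and bounds the number of steps. Sections 4 and 5 verify this condition for the chart (2) and for the exponential map. Section 6 treats rough coefficients.

## 2 Background and notation

We write $\|\cdot\|$ for the operator norm of a matrix or multilinear map, $\|\cdot\|_F$ for the Frobenius norm and $\|\cdot\|_*$ for the trace norm. For symmetric matrices, $A:A'=\mathrm{Tr}(AA')$ and $\Gamma:A=\sum_{ij}A_{ij}\Gamma(e_i,e_j)$. Diagonalizing $A$ shows that $|\Gamma:A|\le n\|\Gamma\|\|A\|$. Implied constants are absolute, except in Section 6.

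### 2.1 Diffusions

The generator of (1) is $L=\frac12a:\nabla^2+b\cdot\nabla$, and $P_t\varphi(x)=\mathbb E_x\varphi(X_t)$. Every function is given the value zero after an explosion, that is, after $X$ leaves all compact subsets of $M$. Our hypotheses will turn out to exclude explosion before time $T$.

**Fact 5.** *Suppose that $a\succ0$ and the coefficients are locally Hölder. For $\varphi\in C_c^\infty(M)$, the function $u=P_t\varphi$ is bounded and continuous on $[0,\infty)\times M$. For $t>0$ it is $C^{1,2}$ and satisfies $\partial_tu=Lu$.*

This follows by solving the Dirichlet problem on an exhaustion of $M$ and applying interior Schauder estimates [Fr64, Ch. 3].

### 2.2 Riemannian geometry

The following facts can be found in [Ch06]. At a point where $a=I$, the Christoffel symbol of the metric $a^{-1}$ is given by
$$2\langle\Gamma(u,v),z\rangle=\langle Da[z]u,v\rangle-\langle Da[u]v,z\rangle-\langle Da[v]u,z\rangle.$$
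Writing $\Gamma_u=\Gamma(u,\cdot)$, we get
$$\|\Gamma\|\le\tfrac32\|Da\|,\qquad \Gamma_u+\Gamma_u^T+Da[u]=0. \tag{5}$$

Let $c$ be a unit-speed geodesic. Let $R(s)$ be the matrix of $R(\cdot,c'(s))c'(s)$ in a parallel orthonormal frame, so that $\mathrm{Tr}\,R(s)=\mathrm{Ric}(c',c')$. Let $Y$ solve the Jacobi equation
$$Y''+RY=0,\qquad Y(0)=0,\qquad Y'(0)=I.$$
The differential of the exponential map at $\rho c'(0)$ is $Y(\rho)/\rho$. Write $\theta$ for its determinant.

Where $\theta>0$ and $\rho>0$, the length $\rho$ is locally a smooth function of the two endpoints of the geodesic. Its gradient in the initial point is $-c'(0)$. In the final point,
$$\nabla\rho=c'(\rho),\qquad\Delta_M\rho=\frac{n-1}\rho+\partial_\rho\log\theta. \tag{6}$$

## 3 Exactness of the Geodesic Walk

Formally, a *chart at $x$* is a smooth map
$$\Psi:[0,h]\times\{|v|^2\le Nh\}\to M$$
such that $\Psi_0(0)=x$ and each $\Psi_t$ is a local diffeomorphism. It comes with a smooth weight $\theta\in[\frac12,2]$ satisfying $\theta(0,0)=1$. The operator $\tilde L$ is defined locally by
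$$(\partial_t+\tilde L)\big[u(t,\Psi_t(v))\big]=\big[(\partial_t+L)u\big](t,\Psi_t(v)).$$

For Brownian motion in the identity chart, the defect is $f_0=(\frac12\Delta-\partial_t)k$. We call a chart *admissible* if
$$|f/\theta-f_0|\le f_0.$$

**Theorem 6.** *Let $K:M\to(0,\infty)$ be continuous and let $\eta>0$. Suppose that every $x$ has an admissible chart, measurable in $x$, with $h=\eta/K(x)$ and with $K\ge K(x)/4$ on its image. If $\bar K=\int_0^TP_sK(X_0)\,ds<\infty$, then the walk halts almost surely and its output has the law of $X_T$. The expected number of proposals is $O(1+\bar K/\eta)$.*

We prove this in the rest of the section.

### 3.1 The truncated Gaussian

The first lemma says that $f_0$ is nonnegative and large enough to absorb a perturbation of the generator. It holds for every $\gamma\in(0,1]$. Put
$$\lambda=\frac{1-\zeta}t=\frac{(t/h)^\gamma(1+w^2)}t.$$

**Lemma 7.** *The function $k$ is $C^2$ for $t>0$, and $\int k(t,v)\,dv\ge1-6(t/h)^\gamma$. On the set $\{\zeta>0\}$ we have*
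$$t<h,\qquad|v|^2\le Nh/2,\qquad 0\le f_0\le18\lambda G_t.$$
*On the same set, for any symmetric matrix $E_2$, vector $E_1$ and scalar $E_0$,*
$$\Big|\tfrac12E_2:\nabla^2k+E_1\cdot\nabla k+E_0k\Big|\le\left(\frac{3\|E_2\|N(1+w)/t+3|E_1||v|/t+|E_0|}{\gamma\lambda}+\|E_2\|\right)f_0. \tag{7}$$

*Proof.* Write $G=G_t$ and $s=(t/h)^\gamma$, and note that $N\ge3$. Under $G$ we have $\mathbb Ew^2=n(n+2)/N^2\le1$. Together with $\zeta_+^3\ge1-3s(1+w^2)$, this gives the bound on the integral.

From now on assume $\zeta>0$. Then $t<h$ and $sw\le\frac12$. Since $t/h\le s$, we get $|v|^2=Ntw\le Nh/2$. Differentiation gives
$$\nabla\zeta=-\frac{4sw}{Nt}\,v,\qquad\Delta\zeta=-\frac{4\gamma sw}t,\qquad\partial_t\zeta=-\frac st\big(\gamma(1+w^2)-2w^2\big).$$
Since $\zeta$ is concave in $v$, it follows that
$$|\nabla\zeta|\le\frac{2|v|}{Nt},\qquad|\nabla\zeta|^2=\frac{16s^2w^3}{Nt}\le3\lambda,\qquad\|\nabla^2\zeta\|_*=|\Delta\zeta|\le\frac2t.$$

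Let $\mathcal A=\frac12\Delta-\frac vt\cdot\nabla-\partial_t$. Because $G$ solves the heat equation,
$$f_0=G\,\mathcal A(\zeta^3)=3G\big(\zeta^2\mathcal A\zeta+\zeta|\nabla\zeta|^2\big),\qquad\mathcal A\zeta=\frac st\big(\gamma-2\gamma w+(2+\gamma)w^2\big).$$
Using $2+\gamma\ge3\gamma$ and $1-2w+3w^2\ge\frac12(1+w^2)$, we find $\gamma\lambda/2\le\mathcal A\zeta\le3\lambda$. Hence
$$G\big(\gamma\lambda\zeta^2+3\zeta|\nabla\zeta|^2\big)\le f_0\le18\lambda G. \tag{8}$$

Finally, $\nabla k=G(-\zeta^3v/t+3\zeta^2\nabla\zeta)$ and
$$\nabla^2k=G\Big[\zeta^3\Big(\frac{vv^T}{t^2}-\frac It\Big)-\frac{3\zeta^2}t\big(v\nabla\zeta^T+\nabla\zeta\,v^T\big)+3\zeta^2\nabla^2\zeta+6\zeta\nabla\zeta\nabla\zeta^T\Big].$$
Therefore
$$k\le G\zeta^2,\qquad|\nabla k|\le3G\zeta^2\frac{|v|}t,\qquad\|\nabla^2k\|_*\le G\Big(5\zeta^2\frac{N(1+w)}t+6\zeta|\nabla\zeta|^2\Big).$$
Comparing these with the lower bound in (8) proves (7). ∎

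### 3.2 The law of one step

Take $\gamma=1$ and fix an admissible chart at $x$. Lemma 7 and the inequality $(1+w^2)G_t\le2\pi_t$ give
$$0\le f\le2\theta f_0\le\frac{144}h\pi_t,\qquad0\le\theta k\le2G_t.$$
So the acceptance probabilities in the algorithm lie in $[0,1]$.

**Lemma 8 (Restarting).** *For every $\tau>0$, the measure*
$$\nu_\tau(dt,dv)=\theta k(\tau,v)\,\delta_\tau(dt)\,dv+\mathbf 1_{t<\tau}\,f(t,v)\,dt\,dv$$
*has total mass one. For every nonnegative measurable $\varphi$,*
$$P_\tau\varphi(x)=\int P_{\tau-t}\varphi(\Psi_t(v))\,\nu_\tau(dt,dv). \tag{9}$$

*Proof.* Let $U$ be either the constant $1$ or the function $U(t,v)=P_{\tau-t}\varphi(\Psi_t(v))$ with $\varphi\in C_c^\infty(M)$. By Fact 5, in both cases $(\partial_t+\tilde L)U=0$ for $t<\tau$.

For $0<t<\min(h,\tau)$, put $H(t)=\int U\theta k\,dv$. The function $\theta k$ is $C^2$ and is supported strictly inside the ball of the chart. Integrating by parts,
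$$H'(t)=\int\big(-\theta k\,\tilde LU+U\,\partial_t(\theta k)\big)\,dv=-\int Uf\,dv.$$

As $t\to0$, the substitution $v=\sqrt t\,z$ and dominated convergence give $H(t)\to U(0,0)$. At the other end, $H(t)$ tends to $\int U\theta k(\tau,v)\,dv$ if $\tau<h$, and to $0$ otherwise. Thus $U(0,0)=\int U\,d\nu_\tau$.

The choice $U=1$ gives the total mass. The other choice gives (9) for test functions. Both sides of (9) are integrals of $\varphi$ against finite measures, so these measures coincide. ∎

A proposal lands in $(dt,dv)$ and is accepted with probability $\nu_\tau(dt,dv)/288$. Hence each proposal is accepted with probability exactly $1/288$, and the accepted pair has law $\nu_\tau$.

### 3.3 Number of steps

*Proof of Theorem 6.* Let $(x_j,\tau_j)$ be the state after $j$ accepted steps, held fixed once $\tau_j=0$. Put $V(\tau,x)=\int_0^\tau P_sK(x)\,ds$.

The chart does not depend on $\tau$. We may therefore apply (9) to $\varphi=K$ at each time $s\in(0,\tau)$ and integrate over $s$:
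$$V(\tau,x)=\int_0^\tau\!\!\int K(\Psi_s(v))\,\theta k(s,v)\,dv\,ds+\int V(\tau-t,\Psi_t(v))\,d\nu_\tau.$$
So $V(\tau_j,x_j)$ is a nonnegative supermartingale that starts at $\bar K$.

By Lemma 7, $\int\theta k(s,v)\,dv\ge\frac14$ for $s\le h/12$. There are two kinds of steps.

- If $\tau\ge h/12$, the supermartingale decreases in expectation by at least $\frac{K(x)}4\cdot\frac14\cdot\frac h{12}=\frac\eta{192}$. The expected number of these steps is at most $192\bar K/\eta$.
- If $0<\tau<h/12$, the step is the last one with probability at least $\frac14$. The expected number of these steps is at most $4$.

Each step takes $288$ proposals in expectation. This proves the cost bound and almost sure termination.

For bounded $\varphi\ge0$, equation (9) says that $P_{\tau_j}\varphi(x_j)$ is a bounded martingale. It starts at $P_T\varphi(X_0)$ and ends at the value of $\varphi$ at the output, so the two have the same expectation. Taking $\varphi=1$ also shows that there is no explosion before time $T$. ∎

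## 4 Equations in coordinates

**Lemma 9.** *There is an absolute constant $\eta_0>0$ such that the chart (2) with $h=\eta_0/(N^2K(x))$ is admissible. Its image lies in $\{x+\sigma(x)z:|z|\le K(x)^{-1/2}\}$.*

*Proof.* The chart commutes with affine changes of variables. Admissibility is also unchanged when space is scaled by $\sqrt{K(x)}$ and time by $K(x)$. So we may assume $x=0$, $\sigma(0)=I$ and $K(0)=1$.

By (5), $\|\Gamma\|\le\frac32$, and hence $|\beta|\le2n$. Let $J(v)=I-\Gamma_v$ be the Jacobian matrix of $\Psi_t$. On the domain of the chart, $|v|^2\le\eta_0/N$ and $nt\le\eta_0$. For small $\eta_0$ we therefore have $|\Psi_t(v)|\le1$ and $\|J-I\|\le\frac12$.

By the chain rule, $\tilde L=\frac12\tilde a:\nabla^2+\tilde b\cdot\nabla$, where
$$\tilde a=J^{-1}a(\Psi)J^{-T},\qquad\tilde b=J^{-1}\Big(b(\Psi)-\beta+\tfrac12\Gamma:\tilde a\Big).$$
Expanding (4),
$$f=f_0+\tfrac12\underbrace{(\tilde a-I)}_{E_2}:\nabla^2k+\underbrace{(\operatorname{div}\tilde a-\tilde b)}_{E_1}\cdot\nabla k+\underbrace{\big(\tfrac12\operatorname{div}\operatorname{div}\tilde a-\operatorname{div}\tilde b\big)}_{E_0}\,k. \tag{10}$$

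At $(t,v)=(0,0)$, equation (5) and the choice of $\beta$ give
$$\tilde a=I,\qquad D\tilde a[u]=\Gamma_u+Da[u]+\Gamma_u^T=0,\qquad\tilde b=0. \tag{11}$$
This is the cancellation on which the geodesic walk of [LV16] is based.

The matrices $J^{-1}$ and $a(\Psi)$, and their first two derivatives in $v$, have norm $O(1)$. Time enters only through $\Psi$, and $|\partial_t\Psi|\le2n$. The product rule and the bound $|\Gamma:A|\le\frac32n\|A\|$ give
$$\|D^2\tilde a\|=O(1),\qquad\|\partial_t\tilde a\|,\ \|\partial_tD\tilde a\|,\ \|D\tilde b\|=O(n),\qquad|\partial_t\tilde b|=O(n^2).$$
Integrating from (11), first in $v$ and then in $t$, we obtain
$$\|\tilde a-I\|=O(|v|^2+nt),\qquad\|D\tilde a\|=O(|v|+nt),\qquad|\tilde b|=O(n|v|+n^2t).$$

Each divergence costs at most a factor of $n$. Recalling that $|v|^2=Ntw$, we get
$$\|E_2\|=O(Nt(1+w)),\qquad|E_1|=O(N|v|+N^2t),\qquad|E_0|=O(N^2).$$
As $|v|\le1$, the numerator in (7) is $O(N^2(1+w^2))$. The denominator is $(1+w^2)/h$. Also $\|E_2\|=O(Nh)$ where $\zeta>0$. Thus
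$$|f-f_0|\le O(N^2h)\,f_0=O(\eta_0)\,f_0,$$
which is at most $f_0$ for small $\eta_0$. ∎

*Proof of Theorem 1.* Apply Theorem 6 with $\eta=\eta_0/N^2$. Formula (10) involves only the coefficients and their listed derivatives at $x$ and at $\Psi_t(v)$. It can be evaluated from them in $\mathrm{poly}(n)$ operations. ∎

*Proof of Corollary 2.* Write $\phi=-\log\det A(x)$ with $A$ affine; polytopes correspond to diagonal $A$. For a direction $u$, let $S_u=A(x)^{-1/2}DA[u]\,A(x)^{-1/2}$. The local norm of $u$ is $\|u\|_x=\|S_u\|_F$.

Up to sign, $D^j\phi(x)[u_1,\dots,u_j]$ is a sum of $(j-1)!$ traces of products of the $S_{u_i}$. For $j\ge2$ it is therefore at most $(j-1)!\prod_i\|u_i\|_x$ in absolute value.

If $\|y-x\|_x\le\frac12$, then $\frac12A(x)\preceq A(y)\preceq\frac32A(x)$. So $y$ is feasible, and the local norms at $x$ and $y$ agree within a factor of $2$. Consequently $\|Da_x\|$ and $\|D^2a_x\|$ are $O(1)$ on this ball. Since $b=-\frac12a\,(D^3\phi:a)$, both $|b_x|$ and $\|Db_x\|$ are $O(n)$ there. An absolute constant is thus a smoothness bound, and Theorem 1 applies. ∎

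## 5 Riemannian manifolds

Assume the hypotheses of Theorem 3 and set $h=1/(3NK)$. Let $x_t$ be the integral curve of $B$ from $x$. It exists for all time because $B$ grows at most linearly. Let $O_t:\mathbb R^n\to T_{x_t}M$ be a parallel orthonormal frame along it. We use
$$\Psi_t(v)=\exp_{x_t}(O_tv),\qquad\theta(t,v)=\det d\Psi_t(v).$$
Write $\rho=|v|$, so that $K\rho^2\le\frac13$ on the chart. The next lemma is a variant of the Jacobi determinant estimate in [LV16].

**Lemma 10.** *Each $\Psi_t$ is a local diffeomorphism, $|\partial_\rho\log\theta|\le\frac23K\rho$, and $\theta\in[\frac12,2]$.*

*Proof.* Put $Z(\rho)=Y(\rho)/\rho$. The Jacobi equation gives
$$Z(\rho)=I-\frac1\rho\int_0^\rho s(\rho-s)R(s)Z(s)\,ds,\qquad Z'(\rho)=-\frac1{\rho^2}\int_0^\rho s^2R(s)Z(s)\,ds.$$
The first identity shows that $\max\|Z\|\le1+\frac16\max\|Z\|$, so $\|Z\|\le2$. It then gives $\|Z-I\|_F\le K\rho^2/3\le\frac13$. Hence $Z$ is invertible and $\|Z(s)Z(\rho)^{-1}-I\|_F\le1$.

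By Cauchy–Schwarz,
$$\big|\mathrm{Tr}\big(R(s)Z(s)Z(\rho)^{-1}\big)\big|\le|\mathrm{Tr}\,R(s)|+\|R(s)\|_F\le2K.$$
Since $\partial_\rho\log\theta=\mathrm{Tr}(Z'Z^{-1})$, the second identity gives the bound on the derivative. Integrating it yields $|\log\theta|\le\frac13$. ∎

*Proof of Theorem 3.* The defect can be computed locally, so $\Psi_t$ need not be injective. Locally, the map $(t,v)\mapsto(t,\Psi_t(v))$ takes $\theta\,dv$ to the Riemannian volume. Regarding $k$ as a function of $t$ and $y=\Psi_t(v)$, we therefore have
$$f/\theta=\tfrac12\Delta_Mk-\operatorname{div}(kB)-\partial_t\big|_yk.$$

Let $c$ be the unit-speed geodesic from $x_t$ to $y$ given by the chart. At fixed $y$, we have $\partial_t\rho=-\langle B(x_t),c'(0)\rangle$. Since $k$ depends only on $t$ and $\rho$, (6) gives
$$\frac f\theta=f_0+\Big(\tfrac12\partial_\rho\log\theta-\langle B(y),c'(\rho)\rangle+\langle B(x_t),c'(0)\rangle\Big)\,\partial_\rho k-k\operatorname{div}B(y). \tag{12}$$
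One geodesic query supplies every term.

The two inner products differ by $\int_0^\rho\langle\nabla_{c'}B,c'\rangle\,ds$, whose absolute value is at most $K\rho$. By Lemma 10, we can apply (7) with
$$E_2=0,\qquad|E_1|\le\tfrac43K\rho,\qquad|E_0|\le nK.$$
This gives
$$|f/\theta-f_0|\le\frac{KN(4w+1)}{(1+w^2)/h}\,f_0\le3KNh\,f_0=f_0.$$
So the chart is admissible. Theorem 6 applies with $\eta=1/(3N)$ and $\bar K\le KT$. ∎

## 6 Rough coefficients

Under the hypotheses of Theorem 4, equation (1) has a weak solution that is unique in law and Markov [SV79, Ch. 7]. We can no longer evaluate the adjoint of the generator. We therefore freeze the metric at the end point of the step and apply $L$ in the starting point, as in Levi's method. The truncation (3) will make every term of the resulting series nonnegative.

In this section $C$ depends only on $\Lambda$ and $\alpha$. Take $\gamma=\alpha/2$. Define $h$ by $N^{1+\gamma}h^\gamma=\delta$, where $\delta=\delta(\Lambda,\alpha)\le1$ is small. Put
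$$v=\sigma(y)^{-1}(x-y),\qquad q_t(x,y)=\frac{k(t,v)}{|\det\sigma(y)|},\qquad r_t(x,y)=(L_x-\partial_t)\,q_t(x,y).$$
Let $G^x_t$ and $\pi^x_t$ be the densities of $x+\sigma(x)z$ when $z\sim G_t$ and $z\sim\pi_t$, respectively.

**Lemma 11.** *For sufficiently small $\delta$,*
$$0\le q_t(x,y)\le2G_t^x(y),\qquad0\le r_t(x,y)\le288\,t^{\gamma-1}h^{-\gamma}\,\pi^x_t(y).$$

*Proof.* Both kernels vanish unless $\zeta>0$. So assume $\zeta>0$, which implies $t\lambda\le1$ and $t\le1$. We have
$$|\det\sigma(y)|\,r_t=f_0+\tfrac12E_2:\nabla^2k+E_1\cdot\nabla k,$$
where $E_2=\sigma(y)^{-1}a(x)\sigma(y)^{-T}-I$ and $E_1=\sigma(y)^{-1}b(x)$. No derivative of the coefficients appears.

By assumption, $\|E_2\|\le C|v|^\alpha=C(Ntw)^\gamma$ and $|E_1|\le C\sqrt n$. Since $\gamma\le\frac12$,
$$\|E_2\|N(1+w)\le C\delta\,t\lambda\le C\delta,\qquad\frac{|E_1||v|}t\le CN\sqrt{w/t}\le C\delta\lambda. \tag{13}$$
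For small $\delta$, Lemma 7 gives $0\le|\det\sigma(y)|\,r_t\le2f_0\le36\lambda G_t(v)$.

It remains to move the base point from $y$ to $x$. The vector $v'=\sigma(x)^{-1}(y-x)$ satisfies $|v'|^2=v^T(I+E_2)^{-1}v$. Hence
$$\left|\log\frac{G_t(v)}{|\det\sigma(y)|\,G^x_t(y)}\right|=\left|\tfrac12\log\det(I+E_2)+\frac{|v'|^2-|v|^2}{2t}\right|\le\|E_2\|N(1+w). \tag{14}$$
By (13), the ratio is at most $2$ for small $\delta$. Likewise $1+w^2\le2(1+w'^2)$, where $w'=|v'|^2/(Nt)$. Together with $(1+w'^2)G_t^x\le2\pi_t^x$, these prove both bounds. ∎

*Proof of Theorem 4.* Fix $\tau\le\tau_0=h(\gamma/576)^{1/\gamma}$. Let $\ell(t)=\gamma t^{\gamma-1}\tau^{-\gamma}$, a probability density on $(0,\tau)$. Lemma 11 gives
$$r_t(x,y)\le\tfrac12\ell(t)\,\pi_t^x(y). \tag{15}$$

Let $Q_t$ and $F_t$ be the operators with kernels $q_t$ and $r_t$, and let $\varphi$ be bounded and uniformly continuous. For $\epsilon\le t\le\tau$, the function $Q_t\varphi$ is $C^{1,2}$ with bounded derivatives. Itô's formula gives
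$$\mathbb E_x\,Q_\epsilon\varphi(X_{\tau-\epsilon})=Q_\tau\varphi(x)+\int_\epsilon^\tau P_{\tau-t}F_t\varphi(x)\,dt.$$

Put $y=x+\sqrt\epsilon\,\sigma(x)z$ with $z$ fixed. As $\epsilon\to0$, the quantity $w$ stays bounded, while $\zeta\to1$ and $E_2\to0$ uniformly in $x$. By (14), $q_\epsilon(x,y)/G^x_\epsilon(y)\to1$. This ratio is at most $2$, so $Q_\epsilon\varphi\to\varphi$ uniformly. Therefore
$$P_\tau=Q_\tau+\int_0^\tau P_{\tau-t}F_t\,dt.$$

The same identity holds at all smaller times, so we can iterate it. By (15), the remainder after $j$ iterations has mass at most $2^{-j}$. Writing $t_0=\tau-t_1-\dots-t_j$, we obtain
$$P_\tau=\sum_{j\ge0}\int_{t_1+\dots+t_j<\tau}Q_{t_0}F_{t_1}\cdots F_{t_j}\,dt_1\cdots dt_j. \tag{16}$$
Every term is nonnegative, so we can sample the sum by rejection.

> 1. Draw $j\ge0$ with probability $2^{-j-1}$, and draw $t_1,\dots,t_j$ independently from $\ell$. Reject if $t_0\le0$.
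> 2. Draw $y_0\sim G^x_{t_0}$, and then $y_i\sim\pi^{y_{i-1}}_{t_i}$ for $i=1,\dots,j$.
> 3. Accept $y_j$ with probability
> $$\frac{q_{t_0}(x,y_0)}{2G^x_{t_0}(y_0)}\prod_{i=1}^j\frac{2r_{t_i}(y_{i-1},y_i)}{\ell(t_i)\,\pi^{y_{i-1}}_{t_i}(y_i)}.$$

Each factor lies in $[0,1]$ by Lemma 11 and (15). By (16), a trial accepts a point of a set $S$ with probability $\frac14P_\tau(x,S)$. So a trial succeeds with probability $\frac14$, and its output then has exactly the law of $X_\tau$ started at $x$. A trial uses $O(1)$ evaluations in expectation.

Finally, divide $[0,T]$ into $\lceil T/\tau_0\rceil$ equal intervals and sample them in turn. Since $1/\tau_0\le Cn^{1+2/\alpha}$, the theorem follows. ∎
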